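\documentclass[11pt,leqno]{article}
\usepackage[total={6in,9in}]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,indentfirst}
\numberwithin{equation}{section}
\newtheorem{THM}{Theorem}[section]
\newtheorem{LEM}[THM]{Lemma}
\newtheorem{COR}[THM]{Corollary}
\newtheorem{CON}[THM]{Conjecture}
\newcommand{\pf}{\noindent\textbf{Proof}.\quad}
\newcommand{\ve}{\varepsilon}
\newcommand{\PP}{\mathcal P}
\newcommand{\step}[1]{\begin{center}#1\end{center}}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\err}{err}

\begin{document}
\title{Edge coloring graphs with linear maximum degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\emph{\textbf{Abstract}.}
Let $G$ be a simple graph with $n$ vertices and maximum degree $\Delta$. Chen, Folz and Shan recently proved that if $n$ is large and $\Delta$ is at least about $n/4$, then $G$ has chromatic index $\Delta$ unless it contains an overfull subgraph. They also showed that this fails for smaller $\Delta$. We give a characterization with no degree restriction: $G$ has chromatic index $\Delta$ if and only if all its quotients with at most $\lceil n/\Delta\rceil^{C}$ vertices are colorable, where $C$ is an absolute constant. Consequently, for every $c>0$, the chromatic index of graphs with $\Delta\ge cn$ can be computed in polynomial time. We also show that overfull subgraphs remain the only obstruction for such graphs if every nontrivial odd cut exceeds $\Delta$ by a constant depending on $c$.

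\section{Introduction}

Graphs are finite and simple, while multigraphs may have parallel edges but have no loops. For a multigraph $G$, we write $e(G)$ for the number of edges, $d_G(v)$ for the degree of $v$, and $\Delta(G)$ and $\delta(G)$ for the maximum and minimum degree. The largest number of edges joining two vertices is $\mu(G)$. For $X\subseteq V(G)$, the \emph{cut} $\partial(X)$ consists of the edges with exactly one end in $X$. An \emph{edge $D$-coloring} gives each edge a color from $\{1,\dots,D\}$ so that adjacent edges have different colors. The least possible $D$ is the \emph{chromatic index} $\chi'(G)$.

By the theorem of Gupta~\cite{Gupta} and Vizing~\cite{Vizing}, a graph of maximum degree $\Delta$ has chromatic index $\Delta$ or $\Delta+1$. It is called \emph{class 1} or \emph{class 2} accordingly, and deciding between the two is NP-complete even for cubic graphs~\cite{Holyer}. A subgraph $H$ is \emph{$\Delta$-overfull} if $e(H)>\Delta\lfloor |V(H)|/2\rfloor$. Such a subgraph forces class 2, and Chetwynd and Hilton~\cite{CH} conjectured a converse.

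\begin{CON}[Overfull conjecture]\label{con}
A graph with $n$ vertices and maximum degree $\Delta>n/3$ is class 1 if and only if it has no $\Delta$-overfull subgraph.
\end{CON}

The following results all concern large $n$. Csaba, K\"uhn, Lo, Osthus and Treglown~\cite{CKLOT} settled the regular case with degree at least about $n/2$. Plantholt and Shan~\cite{PS} proved the conjecture for even $n$ and $\delta(G)\ge(1+\ve)n/2$, with a polynomial time coloring algorithm, and Shan~\cite{ShanOdd} treated odd $n$. Without a minimum degree condition, it was proved for $\Delta\ge 13n/14$ by Shan~\cite{Shan} and for $\Delta\ge(1+\ve)n/2$ by Chen, McDonald and Shan~\cite{CMS}. Finally, Chen, Folz and Shan~\cite{CFS} obtained its conclusion for $\Delta\ge2\lfloor (n-1)/8\rfloor$, and for regular graphs with $\Delta\ge 2\lfloor n/10\rfloor$, and showed that both bounds are sharp. They also treat multigraphs of bounded multiplicity and describe the exceptions in a wider degree range. To our knowledge, neither a characterization nor a polynomial time algorithm was known for $\Delta\ge cn$ with arbitrary $c>0$.

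Such a characterization needs more general obstructions. For a partition $\PP$ of $V(G)$, the \emph{quotient} $G/\PP$ is obtained by identifying each part to one vertex, so that edges inside a part become loops. It is \emph{$D$-colorable} if its edges can be given $D$ colors so that each color has at most $|U|$ ends at each part $U$, a loop having two ends. An edge $D$-coloring of $G$ colors every quotient. If $X$ spans a $\Delta$-overfull subgraph, then the quotient with parts $X$ and $V(G)\setminus X$ is not $\Delta$-colorable. So overfull subgraphs are detected with at most two parts. We show that the number of parts needed in general depends only on $n/\Delta$.

\begin{THM}\label{thm:main}
There is an absolute constant $C$ such that the following holds. Let $G$ be a graph with $n$ vertices and maximum degree $\Delta\ge1$, and let $r=\lceil n/\Delta\rceil$. Then $\chi'(G)=\Delta$ if and only if $G/\PP$ is $\Delta$-colorable for every partition $\PP$ with at most $r^C$ parts. Furthermore, $\chi'(G)$ can be computed deterministically in time $2^{r^C}n^{O(1)}$, and a randomized algorithm finds an optimal coloring in expected time of the same form.
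\end{THM}

The running time is polynomial whenever $\Delta\ge cn$ for a fixed $c>0$, and even when $\Delta\ge n/(\log n)^{1/(2C)}$. By~\cite{Holyer}, it cannot be polynomial in $r$ unless $\mathrm P=\mathrm{NP}$. We next recover the overfull characterization at every linear degree, under a condition on cuts.

\begin{THM}\label{thm:cuts}
For every $c>0$ there is an integer $b$ such that the following holds. Let $G$ be a graph with $n\ge5$ vertices and maximum degree $\Delta\ge cn$. Suppose that $|\partial(X)|\ge\Delta+b$ for every set $X$ of odd size with $3\le |X|\le n-2$. Then $\chi'(G)=\Delta$ if and only if $G$ has no $\Delta$-overfull subgraph.
\end{THM}

If $\delta(G)\ge n/2+b$, then a cut whose smaller side has $j\ge2$ vertices has at least $j(\delta(G)-j+1)\ge\Delta+b$ edges. So Theorem~\ref{thm:cuts} contains the characterizations in~\cite{PS,ShanOdd}.

A connected class 2 graph is \emph{critical} if deleting any edge lowers its chromatic index. Vizing conjectured that such a graph has average degree at least $\Delta-1+3/n$ and independence number at most $n/2$. Cao and Chen~\cite{CC} proved that the average degree is $(1-o(1))\Delta$. For linear $\Delta$ we obtain both conjectures up to an additive constant.

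\begin{COR}\label{cor}
With $r$ and $C$ as in Theorem~\ref{thm:main}, a critical graph has average degree at least $\Delta-r^C$ and independence number at most $n/2+r^C$.
\end{COR}

We do not settle Conjecture~\ref{con} for small $n$, and we do not determine the best exponent $C$. We show in Section~3 that $\Omega(n/\Delta)$ parts can be necessary; whether $O(n/\Delta)$ parts always suffice is left open. All three results come from the following theorem.

\begin{THM}\label{thm:lift}
There is an absolute constant $C_0$ such that the following holds. Let $r\ge2$ and $D$ be integers, and let $G$ be a multigraph with $n\le rD$ vertices, $\Delta(G)\le D$ and $\mu(G)\le r$. In time $(nD)^{O(1)}$ one can find a partition $\PP$ of $V(G)$ with at most $r^{C_0}$ parts such that $\chi'(G)\le D$ if and only if $G/\PP$ is $D$-colorable. Furthermore, a $D$-coloring of $G/\PP$ can be turned into an edge $D$-coloring of $G$ in expected time $2^{r^{C_0}}(nD)^{O(1)}$.
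\end{THM}

Quotients are the amalgamations of Hilton~\cite{Hilton}, and their colorings are a version with loops of the $f$-colorings of Hakimi and Kariv~\cite{HK}. Finishing with a balanced bipartition and K\"onig's theorem is the method of~\cite{PR,Vaughan,PS}; here many bipartitions are used at once. Vertex classes joined by many walks, and the separate treatment of exceptional edges, also appear in~\cite{CFS}.

Section~2 collects notation and preliminary results. Section~3 deduces Theorems~\ref{thm:main} and~\ref{thm:cuts} and Corollary~\ref{cor} from Theorem~\ref{thm:lift}, which is proved in Section~4.

\section{Notation and preliminaries}

We write $x=y\pm z$ for $|x-y|\le z$, and $\poly(x)$ for a quantity at most $x^{O(1)}$, where $x\ge2$.

Given a multigraph $G$ and $D\ge\Delta(G)$, attach $D-d_G(v)$ \emph{half-edges} to each vertex $v$. A half-edge has just one end. Half-edges count as edges from now on, so every vertex meets $D$ edges. A \emph{coloring} is an arbitrary map from the edges to $\{1,\dots,D\}$. It is \emph{proper at $v$} if the edges at $v$ have different colors. It is \emph{$\PP$-balanced} if each color has exactly $|U|$ ends in each part $U\in\PP$. The half-edges fill the unused capacity, so $G/\PP$ is $D$-colorable if and only if there is a $\PP$-balanced coloring. The \emph{type} of an edge is the multiset of parts containing its ends. The \emph{profile} of a color is the vector counting its edges of each type.

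We use the Chernoff--Hoeffding bounds, McDiarmid's bounded differences inequality, and the following results.

\begin{THM}[\cite{Konig}]\label{konig}
If $G$ is a bipartite multigraph, then $\chi'(G)=\Delta(G)$.
\end{THM}

\begin{THM}[\cite{BF}]\label{bf}
Vectors of $\ell_1$-norm at most $1$ can be given signs, in polynomial time, so that their signed sum has $\ell_\infty$-norm at most $2$.
\end{THM}

\begin{THM}[\cite{ES}]\label{es}
A nonnegative integer combination of vectors in $\{-M,\dots,M\}^d$ is a nonnegative integer combination of at most $2d\log_2(4dM)$ of those vectors.
\end{THM}

\begin{THM}[\cite{GKPS}]\label{gkps}
Weights in $[0,1]$ on the edges of a bipartite graph can be randomly rounded to $\{0,1\}$ in polynomial time so that expectations are preserved, integral weighted degrees are preserved, and the variables at each vertex are negatively correlated. In particular, the Chernoff bounds hold for sums over edges with a common end.
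\end{THM}

\begin{THM}[Local Lemma; see~\cite{MT}]\label{lll}
Consider finitely many events determined by independent random variables. Suppose that, for each event, the events sharing a variable with it (itself included) have total probability at most $1/4$. Then some outcome avoids all the events, and resampling finds one in expected polynomial time.
\end{THM}

The next two results are needed only for Theorem~\ref{thm:cuts}. A \emph{brick} is a $3$-connected graph $H$ such that $H-u-v$ has a perfect matching for all distinct $u,v$.

\begin{THM}[\cite{Seymour}]\label{seymour}
Let $G$ be a multigraph of even order with $\Delta(G)\le D$ and no $D$-overfull subgraph. Then edges can be added to $G$ to give a $D$-regular multigraph in which $|\partial(X)|\ge D$ whenever $|X|$ is odd.
\end{THM}

\begin{THM}[\cite{Lovasz}]\label{lovasz}
Let $H$ be a connected graph in which every edge lies in a perfect matching. Suppose that $H$ is bipartite, or is a brick other than the Petersen graph. Then every integer edge weighting with constant weighted degree is an integer combination of perfect matchings.
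\end{THM}

Our first lemma is a variant of the path-counting lemma behind the Balog--Szemer\'edi--Gowers theorem; see~\cite{SSV}.

\begin{LEM}\label{lem:classes}
Let $H$ be a graph with $N$ vertices and $\delta(H)\ge\rho N>0$. In polynomial time, $V(H)$ can be split into $k\le4\rho^{-2}$ classes, each of size at least $\lfloor\rho^3N/8\rfloor$, so that any two vertices of a class are joined by at least $\rho^{11}N^5/7000$ walks of length six.
\end{LEM}

\pf Call two vertices \emph{close} if they have at least $\rho^2N/6$ common neighbors. Say that a neighbor $u$ of $v$ \emph{serves} $v$ if at least two thirds of the neighbors of $u$ are close to $v$. At most $\rho^2N^2/6$ walks $vuw$ end at a vertex not close to $v$. Hence at least $\rho N/2$ vertices serve $v$. If $u$ serves $v$ and $v'$, then at least $\rho N/3$ vertices are close to both, giving at least $\rho^5N^3/108$ walks of length four from $v$ to $v'$.

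As long as at least $\rho N/2$ vertices are unused, some vertex serves at least $\rho^2N/4$ of them; make these a new \emph{core}. We obtain $k\le4\rho^{-2}$ cores. Say that a vertex is \emph{attached} to a core if it has at least $\rho^3N/8$ neighbors there. Every vertex is attached to some core. Counting the edges at a core shows that at least $\rho N/2$ vertices are attached to it. So we can assign each vertex to a core to which it is attached, giving each core at least $\lfloor\rho N/(2k)\rfloor$ vertices. Two vertices assigned to one core are joined by at least $(\rho^3N/8)^2\rho^5N^3/108$ walks of length six. \qed

\medskip
The second lemma equalizes several statistics of the color classes at once.

\begin{LEM}\label{lem:equal}
Let $\PP$ consist of the singletons of a set $Z$ and at most $k$ further parts. Let $L$ be a set of edges and $X\subseteq V(G)\setminus Z$. Let $S_1,\dots,S_j$ be sets of ends, none at $Z$, such that each $S_i$ contains all or none of the ends of $L$ at any given vertex of $X$. Suppose that some $\PP$-balanced coloring has a restriction to $L$ that is proper at $X$. Then there is such a coloring in which each color has $|S_i|/D\pm8kj^2$ ends in $S_i$, for every $i$.
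\end{LEM}

\pf Let $f(\alpha)\in\mathbb Z^j$ count the ends of color $\alpha$ in the sets $S_i$. Among the colorings in question, minimize $\sum_\alpha\|f(\alpha)\|_2^2$. Fix two colors $\alpha,\beta$. Pair the $\alpha$-end with the $\beta$-end at each vertex of $Z$. At each vertex of $X$ where both colors occur on $L$, pair those two ends. Call the other ends of these colors \emph{free}. In each part, pair the free $\alpha$-ends with the free $\beta$-ends; their numbers are equal.

The pairs join the edges into alternating trails, each of which is closed or begins and ends with a half-edge. Choose the free pairs to maximize the number of trails. If a trail used three free pairs in one part, it would traverse two of them in the same order of colors, and exchanging their $\beta$-ends would split it. So each trail has at most $4k$ free ends.

Swapping $\alpha$ and $\beta$ on a trail preserves balance and properness on $L$ at $X$. Only free ends contribute to $f(\alpha)-f(\beta)$, so each trail contributes a vector of $\ell_1$-norm at most $4kj$. By Theorem~\ref{bf}, swapping on suitable trails gives $\|f(\alpha)-f(\beta)\|_\infty\le8kj$, while $f(\alpha)+f(\beta)$ is unchanged. By minimality, $\|f(\alpha)-f(\beta)\|_2\le8kj^2$ already holds. \qed

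\medskip
The third lemma says that, when color classes are small, properness has to be checked at only a few vertices.

\begin{LEM}\label{lem:core}
Let $j\ge2$. Let $L$ be a set of edges, divided arbitrarily into at most $j$ types, with at most $j$ edges joining any two vertices. In polynomial time one can find a set $X$ of $\poly(j)$ vertices with the following property. If a coloring of $L$ is proper at $X$ and uses each color at most $j$ times, then there is a coloring of $L$ that is proper everywhere and gives each color the same profile.
\end{LEM}

\pf Put $M=7j^2$. For each type $t$, let $h_t\ge0$ be the largest integer such that some set $F_t$ of at least $Mh_t$ edges of type $t$ has maximum degree at most $h_t$. This can be found by solving degree-constrained subgraph problems. A maximal set of edges of type $t$ with maximum degree at most $h_t+1$ has fewer than $M(h_t+1)$ edges. So fewer than $2M$ vertices have degree $h_t+1$ in it. Let $A$ consist of these vertices, for all $t$.

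Divide the edges having an end outside $A$ into \emph{pieces}, as follows.
\begin{itemize}
\item The edges of type $t$ that avoid $A$ form a piece of \emph{weight} $h_t$. By maximality, it has fewer than $M(h_t+1)$ edges and maximum degree at most $h_t$.
\item For $x\in A$, the edges of type $t$ from $x$ to vertices outside $A$ form a piece $Q$ with \emph{center} $x$ and weight $\lfloor|Q|/M\rfloor$.
\end{itemize}
Let $X$ consist of $A$ and all ends of pieces of weight less than $h_0=j(|A|+1)$. Then $|X|\le\poly(j)$.

Order the pieces by nondecreasing weight. A \emph{conflict} is a pair of edges with the same color and a common end, and is charged to the later of their pieces. Among the colorings with the given profiles that are proper at $A$, choose one whose sequence of charges is lexicographically least. By hypothesis, nothing is charged to a piece of weight less than $h_0$.

Suppose a conflict is charged to a piece $Q$ of type $t$ and weight $h\ge h_0$. Let $e\in Q$ be an edge of this conflict, with color $\alpha$. A vertex outside $A$ meets at most $jh+j|A|\le2jh$ edges of $Q$ and earlier pieces. Call a color \emph{forbidden} if it occurs on such an edge at an end of $e$ outside $A$. At most $4j^2h$ edges have forbidden colors.

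Let $F=Q$ if $Q$ has a center, and $F=F_t$ otherwise. Then $|F|\ge Mh$, and every vertex other than the center meets at most $h$ edges of $F$. So at most $2jh$ edges of $F$ have an end, other than the center, at which $\alpha$ occurs. Hence some $e'\in F$ has no such end and has a color that is not forbidden. Exchange the colors of $e$ and $e'$. This preserves the profiles and properness at $A$. Now $e'$ is in no conflict, and $e$ conflicts only with edges of later pieces. This contradicts our choice. \qed

\begin{LEM}\label{lem:assign}
Let $E$ be a finite set, let $1/4\le\theta\le1$, and let $\xi>0$ be sufficiently small. Consider \emph{slots} $a$ with positive integer sizes $c_a$ summing to $|E|$, where each element of $E$ \emph{fits} certain slots. Suppose that
\begin{enumerate}[(i)]
\item each slot is fitted by $(1\pm\xi)\theta|E|$ elements;
\item the slots that an element fits have total size $(1\pm\xi)\theta|E|$;
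\item the slots that two given elements both fit have total size at least $|E|/20$.
\end{enumerate}
Then the elements can be randomly assigned to slots that they fit, with exactly $c_a$ elements in slot $a$. An element fitting $a$ goes to $a$ with probability $(1\pm O(\xi))c_a/(\theta|E|)$, and the number of elements of a fixed set that go to $a$ satisfies the Chernoff bounds.
\end{LEM}

\pf Spread weight $c_a$ equally over the pairs $(e,a)$ with $e$ fitting $a$. The total weight at $e$ is $1+y_e$, where $|y_e|\le3\xi$ and $\sum_e y_e=0$. For each unordered pair $e,e'$, move weight $(y_e-y_{e'})/|E|$ from $e$ to $e'$, dividing it among their common slots in proportion to size. Each element now has weight $1$, and the slot totals are unchanged. The weight of $(e,a)$ has changed by at most $120\xi c_a/|E|$, so it is still positive. Apply Theorem~\ref{gkps}. \qed

\section{Proofs of Theorems~\ref{thm:main} and~\ref{thm:cuts}}

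\noindent\textbf{Proof of Theorem~\ref{thm:main}}.\quad
Apply Theorem~\ref{thm:lift} with $D=\Delta$. This gives the characterization and a partition $\PP$ with at most $K=r^{C_0}$ parts. It remains to decide whether a $\PP$-balanced coloring exists.

Let $a$ be the vector counting the edges of each type. By Lemma~\ref{lem:equal} with $Z=X=\emptyset$, we need only consider profiles within $\poly(K)$ of $a/D$. The Steinitz lemma~\cite{GS} says that vectors in $\mathbb R^d$ of norm at most $M$ and sum zero can be ordered so that all partial sums have norm at most $dM$. So the colors can be ordered with the first $i$ profiles summing to within $\poly(K)$ of $ia/D$, for every $i$. As in~\cite{EW}, dynamic programming over $i$, with $2^{\poly(K)}$ states for each $i$, finds such a coloring or shows that there is none. In the first case Theorem~\ref{thm:lift} gives an edge $\Delta$-coloring. In the second, an edge $(\Delta+1)$-coloring can be found in polynomial time~\cite{MG}. \qed

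\medskip
\noindent\textbf{Proof of Theorem~\ref{thm:cuts}}.\quad
Assume that $G$ has no $\Delta$-overfull subgraph. Put $D=\Delta$, $r=\lceil1/c\rceil+1$ and $K=r^{C_0}+1$, and let $b$ be large in terms of $K$. Taking $|X|=3$ shows that $n>D\ge b/2$. Add an isolated vertex if $n$ is odd, and extend the result to a $D$-regular multigraph $G^*$ by Theorem~\ref{seymour}. Call an odd set \emph{nontrivial} if it and its complement both have at least three vertices. In $G^*$ such a set has a cut of size at least $D+b$. Adding one vertex to the smaller side of an even cut then shows that every cut has at least $b$ edges.

Take the partition of Theorem~\ref{thm:lift} for $G$, with the new vertex as an extra part. Let $a_t$ be the number of edges of $G^*$ of type $t$. Here a profile means any nonnegative integer vector, indexed by types with two ends, that has $|U|$ ends in each part $U$. It suffices to write $a$ as a sum of $D$ profiles. In this proof, \emph{bounded} means bounded in terms of $K$. We use three facts.
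\begin{enumerate}[(1)]
\item The difference $x-x'$ of two profiles is a sum of bounded integer vectors, each agreeing with it in sign coordinatewise, such that $x'$ plus any subsum is a profile. This is the finiteness of the Graver basis~\cite{Graver}.
\item Any list of profiles can be replaced by one with the same length and sum whose members are at bounded distance from their average. Indeed, minimize the sum of the squared norms. Then no difference has a repeated summand in (1), since transferring that summand would lower the sum.
\item By Edmonds' theorem on perfect $b$-matchings (see~\cite{Schrijver}), the convex hull of the profiles is defined by $x\ge0$, the degree equations, and $x(\partial S)\ge1$ for all odd unions $S$ of parts. In particular, it contains $a/D$.
\end{enumerate}

By the pigeonhole principle there are $\tau<\tau'\le b$, with $\tau'$ large in terms of $\tau$ and $K$, such that no $a_t$ lies in $(\tau,\tau']$. Call a type \emph{light} if $a_t\le\tau$ and \emph{heavy} otherwise. There are $\ell\le K^2\tau$ light edges. Call a profile heavy if it uses only heavy types. Let $H$ be the graph on $V(G^*)$ joining all pairs of heavy type. It is connected, since $b>\ell$.

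By (2) and (3), for some $j$ the vector $ja$ is a sum of $jD$ profiles at bounded distance from $a/D$. At most $j\ell$ of them are not heavy, and these account for fewer than $ja_t$ edges of any heavy type $t$. So every edge of $H$ lies in a perfect matching of $H$, and some heavy profile $x_0$ is at bounded distance from $a/D$.

\emph{If $H$ is not bipartite, then it is a brick.} Suppose $H-u-v$ has no perfect matching. By Tutte's theorem, $H-S$ has at least $|S|$ odd components for some $S\supseteq\{u,v\}$. Since every edge lies in a perfect matching, $S$ is independent and $H-S$ has exactly $|S|$ components. Their cuts in $G^*$ have total size at most $D|S|+2\ell$. So they are all single vertices, and $H$ is bipartite, a contradiction. Next suppose $\{u,v\}$ separates $H$. A component $Q$ of $H-u-v$ is even, so $Q+u$ and $Q+v$ are nontrivial odd sets. Their cuts have total size at most $2D+2\ell$, again a contradiction.

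\emph{If $H$ is bipartite, then deleting one vertex from each side, or two from each side, leaves a graph with a perfect matching.} The sides have a common size $m$, and each nonempty proper subset $S$ of a side has at least $|S|+1$ neighbors. If equality held with $|S|\le m-2$, then $S$ and its neighbors would form a nontrivial odd set with a cut of size at most $D+4\ell$. The assertion follows from Hall's theorem.

In the bipartite case, regularity shows that the two sides contain equally many light edges. So in both cases there are at most $\ell$ profiles, each with one or two light edges, that together have exactly $a_t$ edges of each light type $t$.

Let $\mathcal G$ consist of those bounded vectors from (1) that are differences of two heavy profiles. Let $y$ be an integer vector on the heavy types with zero ends in total in each part. Lift $y$ to an integer weighting of $H$. Two vertices of one part have a common neighbor, so by shifting weight we can make all weighted degrees zero. By Theorem~\ref{lovasz} and (1), $y$ is an integer combination of $\mathcal G$.

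Given a profile $x$ and a bounded $h$, add to $x_0$, for each coordinate, $h$ summands of $x-x_0$ that are positive there (or all of them, if there are fewer). This gives a profile $x'$ between $x_0$ and $x$, at bounded distance from $x_0$, with $x'_t\ge\min\{x_t,h\}$ for all $t$. So we may take the profiles covering the light edges at bounded distance from $a/D$. For each $g\in\mathcal G$ we may likewise choose heavy profiles $x_g$ and $x_g+g$ at bounded distance from $a/D$.

Subtract from $a$ the profiles covering the light edges, and $M$ copies each of $x_g$ and $x_g+g$ for all $g\in\mathcal G$, where $M$ is bounded and is fixed below. Let $J$ be the number of profiles subtracted, and let $a'$ be the remainder. It vanishes on light types and is nonnegative on heavy types, by the choice of $\tau'$. For a nontrivial odd union $S$ of parts,
\[
a'(\partial S)-(D-J)\ge (a(\partial S)-D)(1-J/D)-O_K(J)\ge0.
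\]
For trivial $S$ the required inequality is a degree equation. By (2) and (3), $a'$ is a nonnegative combination of heavy profiles at bounded distance from one another, with coefficient sum $D-J$.

Round these coefficients down, and add the missing integer amount to one of them. The resulting sum falls short of $a'$ by a vector $y$ as above, with a bound independent of $M$. There are finitely many possibilities for $y$ and $\mathcal G$. So, for a suitable bounded $M$, we have $y=\sum m_gg$ with $|m_g|\le M$. Using $M-m_g$ copies of $x_g$ and $M+m_g$ copies of $x_g+g$ expresses $a$ as a sum of $D$ profiles. \qed

\medskip
\noindent\textbf{Proof of Corollary~\ref{cor}}.\quad
Some quotient $G/\PP$ with at most $K=r^{C_0}$ parts is not $\Delta$-colorable. Suppose a part $U$ has at least $(8K+2)\Delta$ half-edges. Choose an edge $uv$ with $u\in U$. By criticality and Lemma~\ref{lem:equal}, $G-uv$ has a $\PP$-balanced coloring in which every color has at least two half-edges in $U$. Some color has a half-edge in the part of $v$. Giving $uv$ that color colors $G/\PP$, a contradiction. Hence $\sum_v(\Delta-d_G(v))\le10K^2\Delta$, which bounds the average degree. An independent set $I$ satisfies $\Delta|I|-10K^2\Delta\le\Delta(n-|I|)$, which gives the other bound. \qed

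\medskip
Finally, we show that $C\ge1$ is necessary. Repeated Haj\'os joins of the Petersen graph minus a vertex give critical graphs with $\Delta=3$, with $8t+1$ vertices, and with $2t+1$ vertices of degree two; see~\cite{CR}. Suppose two such vertices $u,v$ lie in one part. Take an edge $3$-coloring of $G-uw$, where $w$ is a neighbor of $u$. Then $w$ has degree three in $G$, and the color $\alpha$ missing at $w$ is the only color present at $u$. If $v$ misses a color $\beta\ne\alpha$, then the $(\alpha,\beta)$-path from $u$ ends at $w$, so we may swap the colors on the path from $v$. Thus we may assume that $v$ misses $\alpha$. Giving $uw$ color $\alpha$ now colors the quotient. So every noncolorable quotient has more than $n/4$ parts.

\section{Proof of Theorem~\ref{thm:lift}}

Write $V=V(G)$, and put
\[
\gamma=r^{-50},\qquad \ve=r^{-c},\qquad \Lambda=\ve^{-10},\qquad s=\lceil D^{1/100}\rceil,
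\]
where $c$ is a large absolute constant. The constants hidden in $O(\cdot)$, $\Omega(\cdot)$ and $\poly(\cdot)$ do not depend on $c$. If $D\le r^{c'}$, for an absolute constant $c'$ much larger than $c$, then the partition into singletons proves the theorem. So we may assume that $s$ exceeds every $\poly(\Lambda)$ that occurs below. Define
\[
T=D/2^{\Lambda}\ \text{ if } D\ge2^{\Lambda^4}\ \text{(Case I)},\qquad T=s\ \text{ otherwise (Case II)}.
\]
In both cases $T\ge s$, and $D/T$ exceeds every $\poly(\Lambda)$ that occurs. We write \emph{whp} for probability $1-\exp(-D^{\Omega(1)})$. This allows union bounds over $\poly(D)$ events.

We shall divide the colors into groups and decompose $G$ into bipartite multigraphs, one for each group. The steps are as follows.
\begin{enumerate}[Step 1]
\item Construct $\PP$ by splitting $V$ into classes and taking out a few vertices as singletons.
\item Starting from a $\PP$-balanced coloring, make the profiles few and nearly equal, and make the coloring proper on an exceptional set $L$ of edges.
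\item Divide the colors into groups, and choose a bipartition of $V$ for each group.
\item Give each group edges that cross its bipartition, with the type counts of its colors and with nearly correct degrees.
\item Correct the degrees along alternating paths, and apply Theorem~\ref{konig}.
\end{enumerate}

\step{Step 1: Constructing the partition}

Define a simple graph $G^+$ as follows. Keep one edge from each set of parallel edges with two ends. Add a clique $W$ of $D+1$ \emph{dummy} vertices, and extend the half-edges at each vertex to distinct dummies. Then $G^+$ has $N\le2rD$ vertices and minimum degree at least $D/r\ge N/(2r^2)$. Lemma~\ref{lem:classes} gives classes $U_1,\dots,U_k$, with $k\le r^8$ and $|U_i|\ge\gamma N$. Any two vertices of a class are joined by at least $\gamma N^5$ walks of length six. Put $q=(k+1)^2$ and $B=8k(q+2)^2+1$.

For $Z\subseteq V$, let $\PP_1$ consist of the singletons of $Z$ and the sets $V_i=(U_i\cap V)\setminus Z$. Types refer to $\PP_1$. A type is \emph{inner} if it has no end in $Z$; there are at most $q$ inner types. Let $n_t$ be the number of edges of type $t$, and let $d_t(v)$ be the number of them at $v$. Start with $Z=\emptyset$, and move violating vertices into $Z$, one at a time, until
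\begin{equation}\label{spread}
d_t(v)\le\max\{n_t,T\}/\Lambda\qquad\text{for all inner types $t$ and all } v\in V\setminus Z.
\end{equation}
A move caused by $t$ requires $T/\Lambda<n_t<\Lambda D$, and multiplies $n_t$ by at most $1-1/\Lambda$. Hence $|Z|\le q(1+\Lambda\ln(\Lambda^2D/T))$. So $|Z|\le\Lambda^3$ in Case I, and $|Z|\le\Lambda^6$ in both cases.

An inner type is \emph{main} if $n_t>T$, and \emph{heavy} if $n_t>BD/\ve$. We use the same words for its edges. Let $L$ be the set of edges that are not main. By \eqref{spread},
\begin{equation}\label{few}
\text{each $v\in V\setminus Z$ meets at most $2qT/\Lambda$ edges of $L$ and at most $\ve D$ nonheavy edges.}
\end{equation}

Let $Y$ be the set of $v\in V\setminus Z$ with $d_t(v)\ge n_t/\Lambda^7$ for some main type $t$. Then $|Y|\le\Lambda^8$. From now on, subdivide the types in $L$ according to which ends lie in $Y$. Apply Lemma~\ref{lem:core} to $L$ with $j=\Lambda^{13}$ to get a set $X$. Obtain $\PP$ from $\PP_1$ by making the vertices of $X$ singletons. Then $|\PP|\le\poly(\Lambda)$, which is at most $r^{C_0}$ for a suitable $C_0$.

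If $\chi'(G)\le D$, then $G/\PP$ is $D$-colorable. For the converse, assume from now on that a $\PP$-balanced coloring exists.

\step{Step 2: Improving the balanced coloring}

We find a $\PP_1$-balanced coloring with the following properties.
\begin{enumerate}[P.1]
\item Each color has $n_t/D\pm B$ edges of each main type $t$.
\item The edges of $L$ of any one color have at most $|Z|+B$ ends outside $Z$, and at most $B$ ends in $Y$.
\item There are at most $\poly(\Lambda)$ different profiles.
\item The restriction to $L$ is proper.
\end{enumerate}

The given coloring is $\PP_1$-balanced and proper at $X$. Apply Lemma~\ref{lem:equal} with $X\setminus Z$ and the following sets of ends: those of each main type, those of $L$ outside $Z$, and those of $L$ in $Y$. The last two sets have sizes at most $(|Z|+1)D$ and $D$, respectively. This gives P.1 and P.2, with $L$ still proper at $X$.

Temporarily refine the types in $L$ by recording their ends in $X$. From each refined profile subtract $\lfloor n_t/D\rfloor$ in every main coordinate $t$, and append a coordinate $1$. These vectors have dimension and entries at most $\poly(\Lambda)$. By Theorem~\ref{es}, the $D$ refined profiles can be replaced by $D$ profiles with the same sum, chosen from only $\poly(\Lambda)$ of the original ones. Recolor the edges of each refined type accordingly. Balance, P.1, P.2 and properness of $L$ at $X$ depend only on the refined profiles, so they persist, and P.3 holds. Each color has at most $2|Z|+B\le\Lambda^{13}$ edges in $L$. So Lemma~\ref{lem:core} gives P.4 without changing any unrefined profile.

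\step{Step 3: Grouping the colors and choosing bipartitions}

Call a color \emph{special} if it has an edge of $L$ with no end in $Z$, or if fewer than $s$ colors have its profile. Otherwise call it \emph{ordinary}. This depends only on the profile, and there are at most $\poly(\Lambda)T$ special colors. Let $\pi^*$ be a most common profile. It belongs to $m^*\ge D/\poly(\Lambda)$ colors, which are therefore ordinary.

The edges of $L$ with special colors are \emph{fixed}. Let $E_t$ be the set of edges of type $t$ that are not fixed, and call $t$ \emph{active} if $E_t\neq\emptyset$. If $t$ is active and not main, then $|E_t|\ge s$, and the edges of $E_t$ have one end at a common vertex of $Z$ and no other end in $Z$.

\medskip
\emph{Orientations.} To \emph{orient} an edge is to give each end a sign, with opposite signs if there are two ends. An \emph{oriented type} records the type together with these signs. An active type has one orientation if it has two ends in the same part, and two otherwise.

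For each profile $\pi$, we orient a color class of profile $\pi$ together with a color class of profile $\pi^*$. For each main type, take from both classes the largest even number of edges available in both, and divide them equally between the orientations of that type. By P.1, at most $2B+1$ edges of the type remain in either class. The two classes have equally many remaining ends in each part, so we can identify these ends in pairs within each part. This produces a union of two matchings, with some half-edges. It is bipartite, and a bipartition orients the remaining edges.

The two classes now have the same number $b_\pi(U)$ of positive ends in each part $U\in\PP_1$, and $b_\pi(V_i)=|V_i|/2\pm\poly(\Lambda)$. In both classes,
\begin{equation}\label{half}
\text{a main type $t$ with two orientations has $n_t/(2D)\pm3B$ edges in each.}
\end{equation}
Orient every color of profile $\pi$ in the same way as the first class, through a bijection preserving types.

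\medskip
\emph{Random signings.} A \emph{signing} is a map $\sigma:V\cup W\to\{+,-\}$. Call $V_i$ \emph{large} if $|V_i|\ge\gamma N/3$. Let $\nu_\pi$ be the uniform distribution on the signings that have $b_\pi(U)$ positive vertices in $U$ whenever $U$ is a singleton of $Z$ or a large set $V_i$.

Let $\alpha$ be a color of profile $\pi$. By P.4, its fixed edges are pairwise disjoint. Let $A_\alpha$ be the set of their ends outside $Z$; it is empty if $\alpha$ is ordinary. A signing is \emph{consistent} with $\alpha$ if it agrees with the orientation of these edges. Let $\nu_\alpha$ be $\nu_\pi$ conditioned on consistency. Under $\nu_\alpha$, the signs of any four or fewer vertices outside $Z\cup A_\alpha$ take each pattern with a probability within $D^{-1/2}$ of the uniform one.

An edge \emph{fits} an oriented type $o$ under $\sigma$ if the signs of its ends give it oriented type $o$. Suppose that $o$ orients an active type $t$ and agrees with the signs on $Z$, and that all other signs are independent and uniform. Then an edge of type $t$ fits $o$ with a probability $\theta_t\in\{1/4,1/2,1\}$ depending only on $t$. Any two edges of type $t$ both fit $o$ with probability at least $1/16$. Call $\sigma$ \emph{good} if, for every active $t$ and every orientation $o$ of $t$ agreeing with $\sigma$ on $Z$, the number of edges of $E_t$ that fit $o$ is $(\theta_t\pm\ve)|E_t|$.

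A sample from $\nu_\alpha$ is good with probability at least $1-\ve$. To see this, first let $t$ be main. By P.2 and \eqref{spread}, at most $Bn_t/\Lambda+(|Z|+B)n_t/\Lambda^7\le\ve n_t/3$ of its edges meet $A_\alpha$. The number of other edges that fit $o$ has variance $O(n_t^2/\Lambda)$, again by \eqref{spread}. So Chebyshev's inequality bounds the failure probability by $O(\ve^{-2}/\Lambda)$. If $t$ is active and not main, then at most $r|A_\alpha|\le\ve|E_t|/3$ of its edges meet $A_\alpha$, and the failure probability is $O(\ve^{-2}r/s)$. There are at most $q$ types of the first kind and $\poly(\Lambda)$ of the second.

We now sample lists of $s^3$ signings each, all independently. In Case I, each profile $\pi$ has a list drawn from $\nu_\pi$. In Case II, each ordinary profile $\pi$ has such a list, and each special color $\alpha$ has its own list drawn from $\nu_\alpha$. There are at most $s^5$ samples in all. Let $\Sigma_\alpha$ consist of the good samples consistent with $\alpha$ in the list of $\alpha$ or of its profile. In Case I a sample is consistent with $\alpha$ with probability at least $3^{-2\Lambda^3}\ge1/s$, by P.2. In Case II it always is. The Chernoff bound therefore gives the following whp.
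\begin{enumerate}[S.1]
\item For each $\alpha$ we have $|\Sigma_\alpha|\ge s$. Each sign pattern on at most four vertices outside $Z\cup A_\alpha$ occurs in $\Sigma_\alpha$ with a frequency within $O(\ve)$ of the uniform one.
\end{enumerate}

Call a vertex of $G^+$ \emph{usable} if it is outside $Z$ and meets at most $\ve D$ nonheavy edges of $G$. There are at most $\Lambda^7D$ nonheavy edges. So all but $\Lambda^8$ dummies are usable, and by \eqref{few} so are all vertices of $V\setminus Z$. Let $U_i'=V_i$ if $V_i$ is large. Otherwise let $U_i'$ be the set of usable dummies in $U_i$. In both cases $|U_i'|\ge\gamma N/3$.

A \emph{link} is a path of length six in $G^+-Z$ whose edges are heavy or lie in $W$. Two distinct usable vertices of a class are joined by at least $\gamma N^5/2$ links. Indeed, at most $2\ve N^5$ of the walks between them begin or end with a nonheavy edge, and at most $\poly(\Lambda)N^4$ others fail to be links. The following also hold whp.
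\begin{enumerate}[S.1]\setcounter{enumi}{1}
\item For every sample, every $v\in V\setminus Z$ and every heavy type $t$ with two ends, $d_t(v)/2\pm\ve D$ of the edges of type $t$ at $v$ lead to positive vertices.
\item For any three samples and any three signs, each $U_i'$ has at least $\gamma N/30$ vertices with those signs.
\item Let $u\ne v$ be usable vertices of one class that have equal signs under each of two samples. Then at least $\gamma N^5/3000$ links from $u$ to $v$ have alternating signs under both samples.
\end{enumerate}
For independent uniform signs, McDiarmid's inequality bounds each failure probability by $\exp(-D^{1/2})$. For S.4, note that changing one internal vertex affects at most $5N^4$ links. Each sample is distributed as a uniform signing conditioned on an event of probability at least $D^{-\poly(\Lambda)}$, so the conclusions hold whp for the samples too. Fix lists satisfying S.1--S.4.

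\medskip
\emph{Groups.} Set aside $\lfloor\ve m^*\rfloor$ \emph{spare} colors of profile $\pi^*$. Every other color $\alpha$ independently chooses a uniform member of $\Sigma_\alpha$. Each good sample $\sigma_g$ defines a \emph{group} $g$, consisting of the colors that chose it and some spare colors. Distribute all the spare colors so that a group with $x$ special colors receives at least $D/s^6+x/\ve$ of them. This is possible because $s^5(D/s^6+1)+\poly(\Lambda)T/\ve<\ve m^*/2$. If the list containing $\sigma_g$ belongs to profile $\pi$, or to a color of that profile, then reorient the spare colors of $g$ like the class of profile $\pi^*$ that was oriented together with $\pi$. Every color of $g$ then has $b_\pi(U)$ positive ends in each part $U$.

Let $m_g$ be the number of colors in $g$, and put $p_g=m_g/D\ge s^{-6}$. At least $(1-2\ve)D$ colors are ordinary and not spare. So S.1 and Hoeffding's inequality give the following whp.
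\begin{enumerate}[S.1]\setcounter{enumi}{4}
\item Every $p_g$ is at most $2\ve$. Any two vertices outside $Z$ have equal signs in groups of total size at least $D/3$.
\end{enumerate}

For an active type $t$, a \emph{slot} is a pair $a=(g,o)$, where $g$ is a group and $o$ is an orientation of $t$. Its size $c_a$ is the number of edges of oriented type $o$ that are not fixed and have a color in $g$. Discard slots of size zero. An edge fits $a$ if it fits $o$ under $\sigma_g$. The slot sizes for $t$ sum to $|E_t|$.

We claim that whp the hypotheses of Lemma~\ref{lem:assign} hold for each $E_t$, with $\theta=\theta_t$, $\xi=O(\ve)$, and $1/18$ in place of $1/20$. Condition (i) holds because the samples are good. For (ii) and (iii), fix $e,e'\in E_t$, and weight each color by its number of edges in $E_t$. The spare colors have total weight at most $\ve|E_t|$. Special colors have positive weight only if $t$ is main. In that case, by \eqref{few}, those $\alpha$ for which $A_\alpha$ meets $e$ or $e'$ have total weight at most
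\[
(8qT/\Lambda)(n_t/D+B)\le\ve n_t.
\]
For each remaining color and each orientation that it uses, S.1 shows that $e$ fits with probability $\theta_t\pm O(\ve)$. It also shows that $e$ and $e'$ both fit with probability at least $1/16-O(\ve)$. These colors choose independently, and each has weight at most $2B|E_t|/s$. Hoeffding's inequality proves the claim. Fix groups for which the claim and S.5 hold.

\step{Step 4: Distributing the edges}

We construct edge-disjoint subgraphs $G_g$ covering $G$. Put each fixed edge in $G_g$, where $g$ is the group of its color. The other edges will be assigned to slots, and an edge in a slot of $g$ is put in $G_g$.

Let $t$ be heavy. Every orientation of $t$ agrees with the signs on $Z$. By P.1 and \eqref{half}, it gives a slot $a$ in each group $g$, with $c_a\ge m_g$ and
\begin{equation}\label{rate}
\frac{c_a}{\theta_tn_t}=
\begin{cases}(2\pm O(\ve))p_g&\text{if $t$ has two ends,}\\(1\pm O(\ve))p_g&\text{if $t$ has one end.}\end{cases}
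\end{equation}
Independently for each edge of type $t$, \emph{reserve} it for at most one slot, choosing each slot $a$ that it fits with probability $c_a/(2\theta_tn_t)$. These probabilities sum to $1/2\pm O(\ve)$. Also reserve each edge inside $W$ for one group, choosing $g$ with probability $p_g$. Let $R_g$ be the subgraph of $G^+$ formed by the edges reserved for $g$.

An edge lies in $R_g$ with probability at most $2p_g$. The probability is at least $p_g/3$ if the edge is heavy or inside $W$ and its ends have opposite signs under $\sigma_g$. Whp, the following hold for all groups $g\ne h$.
\begin{enumerate}[R.1]
\item Every degree in $R_g$ is at most $3p_gN$. For distinct $x,y$, at most $5p_gp_hN$ vertices are adjacent to $x$ in $R_g$ and to $y$ in $R_h$.
\item For $u,v$ as in S.4 with respect to $\sigma_g$ and $\sigma_h$, there are $\Omega(\gamma p_g^3p_h^3N^5)$ links from $u$ to $v$ whose signs alternate under both signings and whose edges lie alternately in $R_g$ and $R_h$, starting with $R_g$.
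\end{enumerate}
Property R.1 follows from the Chernoff bound. In R.2 the expectation has the stated order, by S.4. An edge at $u$ or $v$ affects at most $N^4$ links, and any other edge affects $O(N^3)$ links. The squares of these effects sum to $O(N^9)$, while $p_g^3p_h^3\ge s^{-36}$. So McDiarmid's inequality applies.

Whp, reserving takes a fraction $1/2\pm O(\ve)$ of each heavy type, of the edges fitting each of its slots, and of the size of each such slot. The unreserved edges and remaining slot sizes therefore satisfy Lemma~\ref{lem:assign}. Apply that lemma to them, and also to each active type that is not heavy. Every slot $a$ now has exactly $c_a$ edges. By the Chernoff bounds, whp, if $x$ edges of $E_t$ at a vertex fit $a$, then the number of them assigned to $a$ is
\begin{equation}\label{deg}
(1\pm O(\ve))\,\frac{xc_a}{\theta_t|E_t|}\pm D^{2/3}.
\end{equation}

Every edge of $G_g$ with two ends joins vertices of opposite signs under $\sigma_g$. Put $\err(v,g)=d_{G_g}(v)-m_g$, counting half-edges. The slot sizes are exact, so $G_g$ has $m_gb_\pi(U)$ positive ends and $m_g(|U|-b_\pi(U))$ negative ends in each part $U$, where $\pi$ is the profile associated with $\sigma_g$. Hence the errors vanish on $Z$, and
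\begin{equation}\label{zero}
\sum_g\err(v,g)=0,\qquad\sum_{v\in V_i,\ \sigma_g(v)=+}\err(v,g)=\sum_{v\in V_i,\ \sigma_g(v)=-}\err(v,g)=0
\end{equation}
for every $v\in V$, every group $g$ and every large $V_i$.

Let $v\in V\setminus Z$. By S.2, \eqref{rate} and \eqref{deg}, a heavy type $t$ contributes $p_gd_t(v)\pm O(\ve m_g)$ to $d_{G_g}(v)$. A slot of $g$ for any other main type has size at most $2Bm_g/\ve$. So, by \eqref{spread} and \eqref{deg}, that type contributes at most $\ve m_g$. At most $r|Z|$ edges join $v$ to $Z$. At most $\ve m_g$ edges of $G_g$ at $v$ are fixed, since each special color supplies at most one. Together with \eqref{few}, this gives
\begin{equation}\label{small}
|\err(v,g)|\le O(k\ve m_g).
\end{equation}

\step{Step 5: Correcting the degrees}

In this step $\lambda$ denotes a quantity of the form $\ve\poly(r)$, which may increase from one occurrence to the next. By the choice of $c$, it remains much smaller than $\gamma$.

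Let $[v;g,h]$ denote the change that lowers the degree of $v$ by one in $G_g$ and raises it by one in $G_h$. Changes at dummies are ignored. A \emph{switch} is a change
\[
(u,v;g,h)=[u;g,h]-[v;g,h],
\]
where $g\ne h$, the vertices $u,v$ are usable and in one class, $\sigma_g(u)=\sigma_g(v)$ and $\sigma_h(u)=\sigma_h(v)$. We first write down a list of switches that cancels all errors, and afterwards carry them out simultaneously. The \emph{load} of $(v,g)$ is the number of listed switches involving both $v$ and $g$. By \eqref{zero}, the correction needed at $v$ is a sum of \emph{terms} $[v;g,h]$ in which each group $g$ occurs $|\err(v,g)|$ times.

Suppose $V_i$ is not large. For each term $[v;g,h]$ with $v\in V_i$, choose a uniformly random dummy $w\in U_i'$ with the same signs as $v$ under $\sigma_g$ and $\sigma_h$. List the switch $(v,w;g,h)$.

Suppose $V_i$ is large. A \emph{column} of $g$ is the set of positive, or the set of negative, vertices of $V_i$ under $\sigma_g$. By S.5, we can fix a set $\mathcal A$ of groups of total size between $D/10$ and $D/8$. In each column of each $g\in\mathcal A$, pair the units of positive error with the units of negative error, using \eqref{zero}. For such a pair, at $u$ and $v$ respectively, choose $h\notin\mathcal A$ with $\sigma_h(u)=\sigma_h(v)$, with probability proportional to $m_h$. List $(u,v;g,h)$. By S.5, any given $h$ is chosen with probability at most $5p_h$. So whp these switches have loads at most $\lambda m_h$ at every $(v,h)$. The errors that they leave vanish on $\mathcal A$, satisfy \eqref{zero}, and are at most $\lambda m_h$ in absolute value in each group $h$.

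Express the remaining correction on $V_i$ by terms as before. Regard $[v;g,h]$ as an arc from the column of $g$ containing $v$ to the column of $h$ containing $v$. By \eqref{zero}, the resulting digraph is a union of directed cycles. Let one cycle consist of the terms $[v_j;g_j,g_{j+1}]$, with cyclic indices. Choose $h\in\mathcal A$ with probability proportional to $m_h$. For each $j$, choose uniformly a vertex $w_j\in V_i$ that is positive under $\sigma_h$ and has the same signs as $v_j$ under $\sigma_{g_j}$ and $\sigma_{g_{j+1}}$. Then
\[
\sum_j[v_j;g_j,g_{j+1}]=\sum_j(v_j,w_j;g_j,g_{j+1})+\sum_j(w_j,w_{j-1};g_j,h).
\]
All summands on the right are switches, and we list them.

By S.3, each random vertex above is chosen from at least $\gamma N/30$ candidates. Each $h\in\mathcal A$ is chosen for a cycle with probability at most $10p_h$. There are at most $\lambda m_gN$ terms involving $g$, and at most $\lambda DN$ terms in all. So the expected load of each $(v,g)$ is at most $\lambda m_g$. Different cycles make independent choices, and each has length at most $2s^5$. Hence whp the load of every $(v,g)$ is at most $\lambda m_g$.

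Finally, discard switches with $u=v$, and replace each other switch $(u,v;g,h)$ by $(u,v;g,f)$ and $(u,v;f,h)$. Here $f\ne g,h$ is chosen among the groups with $\sigma_f(u)=\sigma_f(v)$, independently and with probability proportional to $m_f$. By S.5 and the Chernoff bound, whp
\begin{equation}\label{load}
\text{each vertex occurs with any two groups $g,h$ in at most $\lambda p_gp_hD$ switches.}
\end{equation}

For each listed switch, independently choose a uniform link from those in R.2. Fix an edge $xy\in R_g$. We bound the expected number of chosen links that contain it. Up to a constant factor, we may assume that $xy$ is the first, second or third edge counted from an end $u$, with $x$ before $y$. Let $h$ be the other group of the switch. We count links with R.1 and switches with \eqref{load}.
\begin{itemize}
\item A switch has $O(p_g^2p_h^3N^4)$ links with $xy$ first, so it chooses one with probability $O(1/(\gamma p_gN))$. This requires $u=x$, and there are at most $\lambda p_gD$ such switches.
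\item A switch has $O(p_g^2p_h^2N^3)$ links with $xy$ second, giving probability $O(1/(\gamma p_gp_hN^2))$. This requires $ux\in R_h$. For each $h$ there are at most $3p_hN\cdot\lambda p_gp_hD$ such switches, and $\sum_hp_h=1$.
\item A switch has $O(p_g^2p_h^3N^3)$ links with $xy$ third, giving probability $O(1/(\gamma p_gN^2))$. At most $\lambda p_gDN$ switches involve $g$.
\end{itemize}
The expectation is therefore $O(\lambda/\gamma)\le1/100$. For each pair of links that share an edge and belong to different switches, consider the event that both are chosen. The events involving a given switch have total probability at most $6/100$. By Theorem~\ref{lll}, the links can be chosen edge-disjoint.

Along the link for $(u,v;g,h)$, move each edge of $G_g$ to $G_h$ and each edge of $G_h$ to $G_g$. An edge to a dummy is treated as the half-edge it represents, and edges inside $W$ are ignored. This carries out the switch and changes no other degree in $V$. The signs alternate along the link under both signings, so every edge with two ends still crosses the bipartition of its group.

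All errors are now zero. After deleting half-edges, each $G_g$ is bipartite with maximum degree at most $m_g$. Theorem~\ref{konig} gives
\[
\chi'(G)\le\sum_gm_g=D.
\]

It remains to check the running times. Step 1 is deterministic and polynomial. The proofs of Lemmas~\ref{lem:equal} and~\ref{lem:core} give polynomial algorithms: in the first we repeatedly lower an integer potential of polynomial size, and in the second we clear the pieces in order. The proof of Theorem~\ref{es} eliminates one vector at a time by finding two disjoint sets of $\poly(\Lambda)$ vectors with equal sums. Exhaustive search does this in time $2^{\poly(\Lambda)}$. In Steps 3--5, every property obtained whp can be checked in polynomial time, and we resample if it fails. Theorems~\ref{konig}, \ref{gkps} and~\ref{lll} all have polynomial algorithms. Enlarging $C_0$ if necessary completes the proof. \qed

\end{document}
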